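\documentclass{article}
\usepackage{fullpage}
\usepackage{enumerate}
\usepackage{amsmath,amsfonts,amsthm}

\newcommand{\etal}{\emph{et~al.}}
\newcommand{\E}{\mathbf{E}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\up}{up}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\gold}{gold}
\DeclareMathOperator{\polylog}{polylog}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}

\begin{document}

\title{Deterministic Undirected Connectivity in Subquadratic Time\\
and Polylogarithmic Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the problem of computing the connected components of an
undirected graph with $n$ vertices and $m$ edges. The graph is stored in
read-only memory, and the algorithm has only polylogarithmic workspace.
For sparse graphs, a random walk decides in $O(n^2)$ time whether two
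vertices are connected. This bound dates from 1979, and all later
time-space trade-offs have a time-space product that is at least
quadratic. The known deterministic algorithms with polylogarithmic
workspace are much slower.

We show that the quadratic bound can be beaten, even without randomness.
There is an absolute constant $c>0$ such that all connected components
can be reported \emph{deterministically} in $O\big((n+m)^{2-c}\big)$ time
with $O(\log^3 n)$ bits of workspace. For this, we run Bor\r{u}vka's
algorithm on a hierarchy of vertex sets that is described by a few short
seeds. We then use a derandomized collision search to show that all but a
polynomially small fraction of the edges can be ignored.
\end{abstract}

\section{Introduction}

Given an undirected graph $G$ with $n$ vertices and $m$ edges, the
\emph{undirected $st$-connectivity} problem asks whether two given
vertices lie in the same component of $G$. Depth-first search solves it
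in linear time and linear space. Aleliunas~\etal~\cite{AKLLR} showed that
a random walk solves it in $O(mn)$ time with $O(\log n)$ bits, and they
asked what lies between these two extremes.

We study the problem in the \emph{limited-workspace model}: the input can
be read but not modified, the output is written sequentially, and only
the read-write memory of the algorithm is counted. The best published
trade-off is due to Kosowski~\cite{Kos}. His randomized algorithm takes
$\widetilde O(m+n^2/S)$ time with $S$ bits of workspace. Thus, for sparse
graphs and polylogarithmic workspace, it is no faster than the random
walk. Kosowski left open whether the time-space product $n^2$ is optimal,
and a significant improvement has been considered unlikely~\cite{AJPW}.
For deterministic algorithms with polylogarithmic workspace, we know of
no published bound that even matches the random walk.

\paragraph{Our results.}
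We show that the product $n^2$ is not optimal for sparse graphs. We give
a deterministic algorithm that reports all components of $G$ in
$O\big((n+m)^{2-c}\big)$ time with $O(\log^3n)$ bits of workspace, for an
absolute constant $c>0$ (Theorem~\ref{thm:main}). For $m\le n^{1+c/2}$,
and in particular for graphs of bounded degree, this improves on the
randomized trade-off by a polynomial factor. The constant $c$ is very
small, and we do not try to optimize it.

Our main tool is an implicit hierarchy of \emph{blocks}, each contained
in a component of $G$. To merge blocks, we need edges that leave them.
Near the top of the hierarchy, it takes about $n$ steps to check whether
an edge leaves its block, so checking all edges takes quadratic time. To
avoid this, we interrupt the construction when only a small power of $n$
blocks remain to be merged. Edges with many parallel copies are then easy
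to discard. We prove that most other edges end in blocks from which a
short random walk spreads out evenly. For such blocks, a collision search
certifies connections polynomially faster than a linear scan, and this
lets us discard most of the remaining edges.

\paragraph{Related work.}
Time-space trade-offs based on landmarks and short random walks were
introduced by Broder~\etal~\cite{BKRU} and improved
in~\cite{BF,Feige,Kos}; see~\cite{AHKNV} for a recent account. Barnes and
Ruzzo~\cite{BR} gave the first deterministic algorithms with polynomial
time and sublinear space. Nisan~\cite{Nisan} reduced the space to
$O(\log^2n)$ bits, and Reingold~\cite{Rei} to $O(\log n)$ bits, both with
running times of large degree. Quadratic lower bounds are known for
restricted graph automata~\cite{BBRRT}, and a slightly superlinear one
for randomized jumping automata with few pebbles~\cite{Edm}. They do not
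apply here, since we scan the input and compute with the names of the
vertices.

We use several known techniques. The shortcuts of
Section~\ref{sec:groups} are a symmetric, local variant of the emulators
of Thorup and Zwick~\cite{TZ}, which are also hopsets~\cite{HP}. In
Section~\ref{sec:simple}, we replace the part of a cycle between two
marked elements by a single edge, as Banyassady~\etal~\cite{BBM} do for
the face-cycles of a plane graph. In Section~\ref{sec:improve}, we fix
random walks by the method of Nisan~\cite{Nisan}. Our collision search is
Pollard's rho method~\cite{Pol} with distinguished points~\cite{vOW}.
Beame~\etal~\cite{BCM} and Bansal~\etal~\cite{BGNV} analyzed this method
on worst-case lists with a random oracle. The idea of replacing the
oracle by several layers of hash functions of bounded independence is due
to Chen~\etal~\cite{CJWW}; see also Lyu and Zhu~\cite{LZ}. We prove all
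the variants that we need.

\section{Preliminaries and Notation}

We describe the input, define the hierarchy that our algorithm builds,
and recall the hash functions that replace its random choices.

\subsection{The Input}

We work on a RAM with words of $\Theta(\log n)$ bits. Each edge consists
of two opposite \emph{half-edges}, each directed from its \emph{tail} to
its \emph{head}. The adjacency arrays of $G$ are stored consecutively. As
in~\cite{Kos}, we assume that the opposite of a half-edge can be located
in polylogarithmic time. This holds if the arrays are sorted or have
cross pointers.

Isolated vertices are trivial to handle. We replace every other vertex,
implicitly, by a path with one vertex for each of its half-edges. Hence,
until Theorem~\ref{thm:main}, we assume that $G$ has vertex set
$\{1,\dots,n\}$ and maximum degree three, and that $n$ is large. A vertex
set is \emph{open} if some edge of $G$ leaves it.

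\subsection{Hierarchies}

Let $r$ be a large integer constant, fixed in Section~\ref{sec:improve},
and let $\varepsilon=6/r$. Let $\kappa=\lfloor(\log n)^{\delta}\rfloor$,
where $\delta=\delta(r)>0$ is so small that each of the finitely many
quantities written as $\kappa^{O(1)}$ below is at most $\sqrt{\log n}$.
We set
\[
 g=\kappa^r,\qquad k=g^r,\qquad f=\kappa^6g,\qquad
 \lambda=\lceil\log^2\kappa\rceil .
\]
Up to the end of Section~\ref{sec:simple}, hidden constants may depend
on $r$.

A \emph{hierarchy} is a sequence of partitions of the vertex set into
\emph{blocks}. The blocks of level $0$ are the single vertices. A block
of level $j\ge1$ lies in one component of $G$, and it is the union of at
most $f$ blocks of level $j-1$, its \emph{children}. The \emph{name} of a
block is its smallest vertex. The hierarchy is not stored. It is accessed
through the operation $\textsc{Siblings}_j$, which receives the name of a
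block of level $j-1$ and returns the names of all children of its parent.

We call level $rs$ \emph{stage $s$}. A block of stage $s$ has at most
$\ell_s=f^{rs}$ vertices. Let $N_s$ be the number of open blocks of stage
$s$, and let $u_s=\ell_s^{1+4/r}u_0$, where $u_0$ is a sufficiently large
power of $\log n$. A hierarchy is \emph{regular} if, for all its levels
and stages,
\begin{enumerate}[({R}1)]
\item $\textsc{Siblings}_{rs+i}$ takes time at most $\kappa f^{i+2}u_s$,
 for $1\le i\le r$; and
\item $N_s\le n/\ell_s^{1-\varepsilon}$.
\end{enumerate}

\begin{observation}\label{obs:nav}
In a regular hierarchy, we can find the block of stage $s$ that contains
a given vertex, and we can list the descendants of this block, in
$u_s\polylog n$ time.
\end{observation}

\begin{proof}
By (R1), $\textsc{Siblings}_j$ takes $f^{j(1+4/r)}\polylog n$ time. For
each $j\le rs$, we call it once on the way up and at most $f^{rs-j}$
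times on the way down.
\end{proof}

\subsection{Hash Functions}

We use the standard fact that a random polynomial of degree less than $d$
over a finite field has $d$-wise independent, uniform values. We also use
the following construction of Alon~\etal~\cite{AGHP}.

\begin{observation}\label{obs:hash}
Let $Q\ge2^b$. There is a family of $O(Q^2\log^2n)$ maps from strings of
$O(\log n)$ bits to strings of $b$ bits, linear over $\mathbb F_2$, under
which two distinct strings collide with probability at most
$2^{-b}+1/Q$.
\end{observation}

\begin{proof}
View a string $e$ as a polynomial $P_e$ over $\mathbb F_2$. Choose $y,z$
in a binary field of size $\Theta(Q\log n)$, and output the first $b$
bits of $yP_e(z)$. For $e\ne e'$, we have $P_e(z)=P_{e'}(z)$ with
probability at most $1/Q$. Otherwise, the difference of the outputs is
uniform.
\end{proof}

A \emph{table} maps addresses of $O(\log n)$ bits to an alphabet of size
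$2^{\kappa^{O(1)}}$. In a \emph{random table}, the entries are uniform
and independent.

\begin{lemma}\label{lem:seeds}
Let $d=\kappa^{O(1)}$. There is a family of $n^{o(1)}$ tables, each given
by a \emph{seed} of $O(\sqrt{\log n})$ bits and readable in
polylogarithmic time, with the following property. If a procedure
adaptively reads at most $d$ entries, then its output distributions for a
random seed and for a random table have statistical distance at most
$1/d$.
\end{lemma}

\begin{proof}
Let $Q=2^b\in[d^3,2d^3)$. A seed consists of a map from
Observation~\ref{obs:hash} and an array of $Q$ symbols. To read an entry,
we hash its address into the array. We can couple the two runs so that
they agree unless two addresses read in the run with the random table
collide. This has probability at most $\binom d2\cdot2/Q\le1/d$.
\end{proof}

Randomness appears only in our analysis. Whenever a random seed is good
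on average, the algorithm tries all seeds and keeps the best one.

\section{Computing Local Groups}\label{sec:groups}

In this section, $\Gamma$ is a graph of maximum degree at most
$\lambda^2$ whose \emph{nodes} have names of $O(\log n)$ bits. A
\emph{query} returns the neighbors of a node. Our goal is to group the
nodes so that a group can be listed with a number of queries that is
close to its size. All random choices for a node are read from its entry
in a table. A probability is \emph{negligible} if it is
$\kappa^{-\omega(1)}$.

\subsection{Shortcuts}

Let $R_i(v)$ be the smallest radius such that at least $\kappa^i$ nodes
are within this distance of $v$, or $\infty$ if there is none. The values
of $R_i$ at adjacent nodes differ by at most one, if they are finite. Let
$B_i(v)$ be the set of nodes at distance less than $R_i(v)$ from $v$.
Breadth-first search finds $B_i(v)$ with fewer than $\kappa^i$ queries.

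For $0\le i\le r^2$, we put each node into a set $T_i$ independently with
probability $\min\{1,\lambda/\kappa^i\}$. Two distinct nodes $a,b\in T_i$
are joined by a \emph{shortcut of type $i$} if $a\in B_{i+1}(b)$, if
$b\in B_{i+1}(a)$, and if each of these two balls has at most $\kappa^2$
nodes of $T_i$. Let $\Gamma^+$ be the multigraph of all shortcuts. It has
degree $O(\kappa^2)$, and the shortcuts of type $0$ include all edges of
$\Gamma$ between distinct nodes. The shortcuts of type $i$ at a node can
be listed with $2\kappa^{i+3}$ queries. Thus, the \emph{weight}
\[
 w(v)=\sum_{i\,:\,v\in T_i}2\kappa^{i+3}\ \ge 1
\]
bounds the number of queries for listing all shortcuts at $v$. It is
known without any query, and $\E[w(v)]\le\kappa^4$.

\begin{lemma}\label{lem:hop}
There is an integer $\beta=(\log\kappa)^{O(1)}$ with the following
property. Let $j\le r^2+1$, and let $v$ be a node whose component has at
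least $\kappa^j$ nodes. Except with negligible probability, at least
$\kappa^j$ nodes are within $\beta$ hops of $v$ in $\Gamma^+$.
\end{lemma}

\begin{proof}
A \emph{move} leads from a node $x$ to any node within distance $R_j(x)$
of $x$. Only $\kappa^{O(1)}$ nodes are within $j+1$ moves of $v$. By
Chernoff bounds, except with negligible probability, the following holds
for each such node $x$ and each $i<j$: some node of $T_i$ is within
distance $R_i(x)$ of $x$, and $B_{i+1}(x)$ has at most $\kappa^2$ nodes
of $T_i$.

We show by induction on $i\le j$ that if $u$ is within $j-i$ moves of
$v$, then every node $u'$ with $\dist(u,u')\le R_i(u)$ is within
$\beta_i=(\log\kappa)^{O(1)}$ hops of $u$. We can take $\beta_0=0$. For
the step from $i$ to $i+1$, follow a shortest path from $u$ to $u'$.
Suppose we are at a node $x$ at distance $D\ge1$ from $u'$. Then
$R_{i+1}(x)\ge D$. Let $y$ be the node that lies $h=\lceil D/10\rceil$
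edges further along the path.

If $h=1$, then $y$ is one hop from $x$. If $R_i(x)\ge h$ or
$R_i(y)\ge h$, then $y$ is within $\beta_i$ hops of $x$. Otherwise, there
are $a,b\in T_i$ with $\dist(x,a)\le R_i(x)<h$ and
$\dist(y,b)\le R_i(y)<h$. Since $D\ge11$, we have $5h\le D$, and so
\[
 \dist(a,b)<3h\le D-2h\le\min\{R_{i+1}(a),R_{i+1}(b)\}.
\]
Hence, $a$ and $b$ are equal or joined by a shortcut, and $y$ is within
$2\beta_i+1$ hops of $x$. Since $D\le\kappa^j$, we reach $u'$ after
$O(\log\kappa)$ such advances. Thus,
$\beta_{i+1}=O(\log\kappa)\cdot(2\beta_i+1)$ suffices.
\end{proof}

\subsection{Long Cycles}

We replace each edge of $\Gamma^+$ by $4\beta$ arcs in each direction. A
\emph{transition system} consists of a bijection from the incoming to the
outgoing arcs at every node. It decomposes the arcs into closed walks.
The \emph{cycle of $v$} is the closed walk that starts with the first
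outgoing arc of $v$.

\begin{lemma}\label{lem:cycle}
Fix $\Gamma^+$, and suppose that $z$ nodes are within $\beta$ hops of
$v$. If the bijections are uniform and independent, then the cycle of $v$
visits at least $z/2$ nodes with probability at least $1/2$.
\end{lemma}

\begin{proof}
Let $C$ be the cycle of $v$, let $xy$ be an edge of $\Gamma^+$, and fix
the bijections at all nodes other than $x$. This determines the
\emph{excursions} from $x$ back to $x$, and it determines whether $C$
visits $x$. If it does, the first arc of $v$ lies on one of the
excursions. The bijection at $x$ induces a uniform permutation of the
excursions, and $4\beta$ of them begin with an arc to $y$. In a uniform
permutation, the cycle of a given element avoids $4\beta$ other given
elements with probability $1/(4\beta+1)$. Hence, $C$ visits $x$ but not
$y$ with probability less than $1/(4\beta)$. By a union bound along a
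path, $C$ misses each of the $z$ nodes with probability at most $1/4$.
The claim follows from Markov's inequality.
\end{proof}

\subsection{The Groups}

We now cut the long cycles into pieces at $r$ different scales. Since a
cycle can be followed in both directions, a group can find its members
almost as fast as a member finds its group.

\begin{lemma}\label{lem:groups}
Every table defines partitions $\mathcal Q_0,\dots,\mathcal Q_r$ of the
nodes into \emph{groups}, where $\mathcal Q_0$ consists of singletons,
such that the following holds.
\begin{enumerate}[(i)]
\item Each group of $\mathcal Q_i$ lies in a component of $\Gamma$ and is
 the union of at most $f$ groups of $\mathcal Q_{i-1}$.
\item Given a node, we can list its group in $\mathcal Q_i$, divided into
 groups of $\mathcal Q_{i-1}$, with $f^{i+2}$ queries, $\kappa^{O(1)}$
 words of workspace, and polylogarithmic additional time.
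\item There are numbers $X_v\in\{0,\dots,r+1\}$, each computable from
 $\kappa^{O(1)}$ queries and table entries, such that at most
 $\sum_vX_v$ groups of $\mathcal Q_r$ are not entire components of
 $\Gamma$. For a random table, $\E[X_v]\le2\kappa^4/k$.
\end{enumerate}
\end{lemma}

\begin{proof}
The table determines $\Gamma^+$ and $\lambda$ independent transition
systems. Let $U_0$ be the set of all nodes. For $1\le i\le r$, we put
each node $v$ into $U_i$ with probability $\min\{1,w(v)/g^i\}$, using
fresh randomness.

We define a partial map $\up_i$ into $U_i$. Given $v$, we try the
transition systems in order. Let $v=v_0,v_1,\dots$ be the distinct nodes
on the cycle of $v$, in order of first appearance, and let $v_h$ be the
first of them in $U_i$. The attempt succeeds if $v_h$ exists, and if
$v_0,\dots,v_{h-1}$ have total weight at most $\lambda g^i$ and include
at most $\kappa g$ nodes of $U_{i-1}$. We let $\up_i(v)$ be the node
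$v_h$ of the first successful attempt. Since we can store the shortcuts
of all visited nodes, this takes at most $\lambda^2g^i$ queries.

Next, given $b\in U_i$, we find all $v\in U_{i-1}$ with $\up_i(v)=b$. If
$v\ne b$, the walk from $v$ enters $b$ from a node of weight at most
$\lambda g^i$. It thus uses a shortcut of a type $i'$ with
$2\kappa^{i'+3}\le\lambda g^i$. We list the shortcuts of these types at
$b$ with $2\lambda g^i$ queries. From each of their arcs into $b$, we
walk backwards in each transition system. We stop before the distinct
nodes that we have seen include a node of $U_i$, have weight more than
$\lambda g^i$, or include more than $\kappa g$ nodes of $U_{i-1}$.
Together with $b$, the nodes of $U_{i-1}$ on these walks give
$O(\lambda\cdot\beta\kappa^2\cdot\kappa g)\le f$ candidates, which
include all the desired nodes. We evaluate $\up_i$ on each candidate. In
total, we use at most $3f\lambda^2g^i$ queries.

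We define $\mathcal Q_i$ separately on each component. Suppose the
component has at least $\kappa g^i$ nodes. Then we apply
$\up_1,\dots,\up_i$ in turn to each node, for as long as they are
defined. Two nodes are in the same group if they make the same number of
steps and end at the same node. Suppose now that the component has fewer
than $\kappa g^i$ nodes. If it consists of at most $f$ groups of
$\mathcal Q_{i-1}$, we merge them all. Otherwise, we leave them
unchanged. This gives~(i).

For~(ii), we distinguish the two cases with $\kappa g^i$ queries. In the
second case, we have then read the whole component. In the first case, we
go up and then descend recursively, using
$O\big(\sum_{i'\le i}f^{i-i'}\cdot f\lambda^2g^{i'}\big)=o(f^{i+2})$
queries.

For~(iii), we first show that if the component of $v$ has at least
$\kappa g^i$ nodes, then $\up_i(v)$ is undefined with negligible
probability. By Lemmas~\ref{lem:hop} and~\ref{lem:cycle}, except with
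negligible probability, one of the $\lambda$ cycles of $v$ visits at
least $\kappa g^i/2>\lambda g^i$ nodes. Fix this cycle, and consider the
shortest prefix of $v_0,v_1,\dots$ of weight more than $\lambda g^i$. It
avoids $U_i$ with probability at most $e^{-\lambda}$. Without its last
node, it has at most $\lambda g$ nodes of $U_{i-1}$ in expectation, and
so it has more than $\kappa g$ with negligible probability. If neither
event occurs, the attempt succeeds.

If the component of $v$ has at least $\kappa k$ nodes, let $X_v$ be the
number of $i$ for which $\up_i(v)$ is undefined, plus one if $v\in U_r$.
Each group is then counted at the node where its members end, and
$\Pr[v\in U_r]\le\kappa^4/k$. If the component is smaller, let $X_v$
indicate that it is not a single group of $\mathcal Q_r$. This has
negligible probability. Indeed, let $i\ge1$ be minimal such that the
component has fewer than $\kappa g^i$ nodes. If $i=1$, it is merged,
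because $\kappa g\le f$. If $i>1$, it has at most $\kappa^5g$ nodes of
$U_{i-1}$ in expectation, and the nodes join $U_{i-1}$ independently.
Except with negligible probability, it thus has at most $f$ such nodes,
and $\up_1,\dots,\up_{i-1}$ are defined on all of it. In that case, it is
merged in $\mathcal Q_i$.
\end{proof}

\section{An Almost Quadratic Algorithm}\label{sec:simple}

To add a stage to a hierarchy, we apply Lemma~\ref{lem:groups} to a
sparse graph $\Gamma$ on the current blocks. We can afford to search for
suitable edges of $G$ once, but we cannot store them, and we cannot
repeat the search for every query. Instead, we use these edges only to
select the seeds that define $\Gamma$.

\subsection{Linkings}

Each block has $\lambda$ \emph{ports}. A \emph{linking} of level $j$ is
an involution on the ports of the blocks of level $j$ that pairs only
ports of blocks in the same component of $G$. We call the pairs
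\emph{links}. The edges of $G$ form a linking of level $0$.

\begin{lemma}\label{lem:link}
Suppose we have a regular hierarchy up to stage $s$. Let $\mathcal A$ be
a family of open sets, each the union of at most $\kappa k$ blocks of
stage $s$. Suppose that in time $T$, we can enumerate the sets of
$\mathcal A$, each with its blocks and an edge that leaves it. Then, in
$n^{o(1)}(T+|\mathcal A|u_s)$ time, we can find a linking of level $rs$
such that at least half of the sets are left by a link. The linking is
given by $\lambda rs$ seeds, and it can be evaluated in time $u_s$.
\end{lemma}

\begin{proof}
We turn a linking $\alpha$ of level $j-1$ into a linking of level $j$,
for $j=1,\dots,rs$. For a block $X$ of level $j$, let $Z_X$ consist of
the ports of the children of $X$ and of one new element $o_X$, the
\emph{mark} of $X$. We set $\alpha(o_X)=o_X$. A table provides a bit and
a permutation of $Z_X$ for each $X$. Let $\varphi$ be the union of these
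permutations, and let $\psi=\alpha\circ\varphi$. A \emph{strand} is the
part of a cycle of $\psi$ from one mark to the next. We link $X$ and $Y$
if a strand with at most $30f\lambda$ steps leads from $o_X$ to $o_Y$,
the bit of $X$ is $0$, and the bit of $Y$ is $1$. This gives a matching
that respects the components of $G$. We evaluate it by following $\psi$
or $\psi^{-1}$. The new linking consists of $\lambda$ such matchings, one
for each port number, and each with its own seed.

An evaluation at level $j=rs'+i$ takes $O(f\lambda)$ evaluations of
$\alpha$ and of $\textsc{Siblings}_j$. By (R1) and induction, it takes
time at most $\kappa^{i+1}f^{i+3}u_{s'}$. For $i=r$, this is at most
$f^{r+4}u_{s'}=u_{s'+1}$.

Let $A\in\mathcal A$, and suppose we know a link $y=\alpha(x)$ with
$x\in Z_X$ and $y\in Z_Y$, where $X$ is inside $A$ and $Y$ is outside.
Consider a random table. The cycle of $\psi$ through $y$ contains $o_Y$
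with probability $1/2$, because exchanging $\varphi(y)$ and
$\varphi(o_Y)$ turns this event into its complement. Hence, with
probability at least $1/2$, the element $y$ lies on a strand. So one of
the following events has probability at least $1/6$.
\begin{enumerate}[(a)]
\item The strand through $y$ starts inside $A$ and ends outside $A$.
\item The strand through $y$ ends inside $A$. After we exchange
 $\varphi(y)$ and $\varphi(o_Y)$, the strand that starts at $o_Y$ ends
 inside $A$.
\item The strand through $y$ starts outside $A$. After we exchange
 $\varphi^{-1}(x)$ and $\varphi^{-1}(o_X)$, the strand that ends at $o_X$
 starts outside $A$.
\end{enumerate}
The exchanges preserve the distribution of $\varphi$. Therefore, with
probability at least $1/6$, one of three strands has exactly one end in
$A$: the strand through $y$, the strand from $o_Y$, or the strand to
$o_X$.

We find these strands by two forward and two backward walks. Until a walk
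reaches a mark or closes up, each step reveals a new value of $\varphi$
or of $\varphi^{-1}$. This value is a mark with conditional probability
at least $1/(f\lambda+1)$. Thus, some walk has more than
$10(f\lambda+1)$ steps with probability at most $4e^{-10}$. The two bits
are right with probability $1/4$. By Lemma~\ref{lem:seeds}, for a random
seed, the truncated walks yield a link of level $j$ that leaves $A$ with
probability at least $1/30$.

We choose the $\lambda$ seeds of level $j$ one after another. Each time,
we take the seed that serves the most sets that were served at level
$j-1$ but are not yet served at level $j$. For this, we enumerate
$\mathcal A$ once per seed, and we recompute the links of each set from
its given edge, in $u_s\polylog n$ time. At each of the $O(\log n)$
levels, we lose at most a fraction $(29/30)^\lambda\le1/\log^2n$ of the
sets.
\end{proof}

\subsection{The Algorithm}

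It remains to supply the edges for Lemma~\ref{lem:link}. Let
$s_1\le s_2$. An \emph{$(s_1,s_2)$-certificate} $F$ assigns to each open
block $x$ of stage $s_1$ a list $F(x)$ of half-edges with tails in $x$,
such that every open union $A$ of blocks of stage $s_2$ is left by a
half-edge of some $F(x)$ with $x\subseteq A$. We write $|F|$ for the
total length of the lists. Each list is generated from the name of its
block, and $T_F$ denotes the total time for generating all of them.

\begin{lemma}\label{lem:stage}
Suppose we have a regular hierarchy up to stage $s$ and an
$(s_1,s_2)$-certificate $F$ with $s_2\le s$. We can extend the hierarchy
to a regular hierarchy up to stage $s+1$ in time
\[
 n^{o(1)}\big(nu_{s_1}+T_F+(N_{s_1}+|F|)u_s\big).
\]
\end{lemma}

\begin{proof}
We build a graph $\Gamma$ on the blocks of stage $s$ in rounds, as in
Bor\r{u}vka's algorithm. Initially, $\Gamma$ has no edges. A component of
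$\Gamma$ is \emph{small} if it has fewer than $\kappa k$ nodes. In each
round, we apply Lemma~\ref{lem:link} to the family $\mathcal A$ of the
small open components, and we add the links to $\Gamma$. Every set that
is left by a link merges with another component, so $|\mathcal A|$ drops
by at least a quarter. After $O(\log\kappa)$ rounds, we have
$|\mathcal A|\le N_s/k$. The degree of $\Gamma$ is at most $\lambda^2$,
and a query takes $O(\lambda^2u_s)$ time.

To enumerate $\mathcal A$, we scan the vertices and use
Observation~\ref{obs:nav} to find the names of the open blocks of stage
$s_1$. For each name, we find its block of stage $s$ and explore up to
$\kappa k$ nodes of $\Gamma$ from there. If the component is small and
the name is its smallest vertex, we list its blocks $x$ of stage $s_1$.
We then locate the heads of the half-edges in the lists $F(x)$. Since $F$
is a certificate, we find an edge that leaves the component if there is
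one. This takes the time stated in the lemma. The same scan enumerates
the open blocks of stage $s$.

We now apply Lemma~\ref{lem:groups} to $\Gamma$, with the seed that
minimizes the sum of $X_v$ over the open blocks. The other blocks are
entire components of $\Gamma$ and can be ignored. By
Lemma~\ref{lem:seeds}, the sum is at most $3\kappa^4N_s/k$. The groups of
$\mathcal Q_i$ form level $rs+i$, and (R1) follows from
Lemma~\ref{lem:groups}(ii). An open block of stage $s+1$ is a proper part
of a component of $\Gamma$, a small open component, or a component with
at least $\kappa k$ nodes. Hence,
$N_{s+1}\le\kappa^5N_s/k\le N_s/f^{r-6}$, which gives (R2).
\end{proof}

\begin{theorem}\label{thm:simple}
Let $\ell_s\le n^2$. We can build a regular hierarchy up to stage $s$ in
$n^{1+o(1)}u_s$ time, using $O(\log^3n)$ bits of workspace.
\end{theorem}

\begin{proof}
We apply Lemma~\ref{lem:stage} repeatedly with the $(0,0)$-certificate
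that consists of all half-edges. There are $O(\log n/\log\kappa)$ stages,
so we store $O(\log n)$ linkings. Each has $O(\lambda\log n)$ seeds of
$O(\sqrt{\log n})$ bits. A linking of level $j$ calls only
$\textsc{Siblings}_j$ and a linking of level $j-1$, and
$\textsc{Siblings}_j$ calls only linkings of lower levels. The recursion
thus has depth $O(\log n)$, and each call needs
$\kappa^{O(1)}\le\sqrt{\log n}$ words.
\end{proof}

By (R2), no block is open once $\ell_s^{1-\varepsilon}>n$. The blocks are
then the components of $G$, and we have used $n^{2+O(\varepsilon)}$ time.

\section{Improvement via a Sparse Certificate}\label{sec:improve}

The last stages of Theorem~\ref{thm:simple} are expensive because they
locate the endpoints of all edges. We now construct a certificate of
strongly sublinear size that can be generated in strongly subquadratic
time.

Let $\gamma>0$ be a small constant. Let $s_1$ be maximal with
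$\ell:=\ell_{s_1}\le n^{1-7\gamma}$, and let $s_2$ be maximal with
$t:=\ell_{s_2}/\ell\le n^\gamma$. Both bounds are tight up to a
logarithmic factor. We set $M=n/\ell\ge t^7$ and $q=t^{-1/40}$. The
notation $O^*(\cdot)$ hides a factor $n^{O(\varepsilon)}$. The constants
in the exponents of $n^{O(\varepsilon)}$ and of $M^{O(1)}$ are absolute.
We first fix $\gamma$ so that all quantities written as $M^{O(1)}$ are at
most $\sqrt n$. We then fix $r$ so that all hidden factors are at most
$n^{\gamma/100}$.

Suppose we have a regular hierarchy up to stage $s_2$. We call the blocks
of stage $s_1$ \emph{tiles} and the blocks of stage $s_2$ \emph{colors}.
Each color contains at most $t$ tiles. There are $O^*(M)$ open tiles and
at most $N=\lceil n^\varepsilon M/t\rceil$ open colors. We can find or
list a tile in $O^*(\ell)$ time, and we can find its color in
$O^*(t\ell)$ time.

\subsection{Sampling the Edges}

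A half-edge \emph{belongs} to the tile of its tail, and its \emph{target}
is the tile of its head. We divide the at most $3\ell$ half-edges of an
open tile into \emph{bundles}. We start with a single bundle. As long as
a bundle has at least $\ell/t^2$ half-edges, we split it by the next bit
of the name of the target, until all bits are used. This gives
$O(t^2\log n)$ bundles. A depth-first traversal enumerates them with
$O(t^2\log n)$ scans of the tile. For all open tiles, this takes
$O^*(t^2n\ell)$ time.

A bundle and its half-edges are \emph{heavy} if the bundle has size at
least $\ell/t^2$, and \emph{light} otherwise. All half-edges of a heavy
bundle have the same target. A half-edge from $x$ to $y$ is light if and
only if fewer than $\ell/t^2$ half-edges lead from $x$ to $y$. Hence, the
opposite of a light half-edge is light.

We number the half-edges, and we identify an edge with the smaller of its
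two numbers. This is a vector in $\mathbb F_2^b$ with $2^b=\Theta(n)$.
Let $p$ be the power of $1/2$ with $t^4\le p\ell<2t^4$.

\begin{lemma}\label{lem:sample}
In $O^*(n^2/t)$ time, we can find a basis of a subspace
$H\subseteq\mathbb F_2^b$ with $|H|=O(pn)$ such that
\[
 \sum_C\big|\,|C\cap H|-p|C|\,\big|=O^*(pn/t).
\]
Here, $C$ ranges over all bundles, viewed as multisets of edges.
\end{lemma}

\begin{proof}
We treat $\mathbb F_2^b$ as one more bundle, so there are $Z=O^*(Mt^2)$
bundles. We start with $H_0=\mathbb F_2^b$ and halve it $\log_2(1/p)$
times. In round $i$, we consider the maps $\chi$ to one bit from
Observation~\ref{obs:hash}, with $Q=2t^2$. We take the map that minimizes
\[
 \Delta_i=\sum_C\Big|\sum_{e\in C\cap H_i}(-1)^{\chi(e)}\Big|,
\]
and we set $H_{i+1}=H_i\cap\ker\chi$. An edge occurs at most twice in a
bundle. So, for a random $\chi$, the inner sum has second moment at most
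$2|C\cap H_i|+|C\cap H_i|^2/t^2$. Since $\sum_C|C\cap H_i|\le3|H_i|$, the
Cauchy--Schwarz inequality gives $\Delta_i\le\sqrt{6Z|H_i|}+3|H_i|/t$.

The round increases $\sum_C\big|2^i|C\cap H_i|-|C|\big|$ by at most
$2^i\Delta_i$. As long as $|H_i|\le2^{b+1-i}$, this is
$O(\sqrt{Zn/p}+n/t)=O^*(n/t)$. The bound on $|H_i|$ follows by induction,
using the extra bundle. Each of the $O(\log n)$ rounds tries $O^*(t^4)$
maps, so the total time is $O^*(t^6n\ell)=O^*(n^2/t)$.
\end{proof}

The edges in $H$ and their half-edges are \emph{sampled}. We regard
$H\times\{0,1\}$ as an array of $O(pn)=M^{O(1)}$ \emph{slots}. Each
sampled half-edge occupies one slot, the other slots are empty, and a
slot can be read in polylogarithmic time. Let $\mathcal X$ be the set of
tiles that have a sampled half-edge. Using the slots, we can enumerate
$\mathcal X$ without repetitions in $M^{O(1)}\ell$ time. Thus, we can
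afford exhaustive searches that involve only the sample.

\subsection{Lists of Colors}

Next, we give each tile a list of colors that it can reach in the sample.
In the list of a \emph{flat} tile, no color is frequent. More precisely,
let $\nu_x$ be the distribution of a uniformly random entry of the list
of $x$. We call $x$ flat if $\|\nu_x\|^2\le\xi_0:=4/\sqrt t$, where
$\|\cdot\|$ is the Euclidean norm.

\begin{lemma}\label{lem:lists}
In $O^*(n^{3/2})$ time, we can compute $O(\log^2n)$ bits that define, for
each tile $x$, a list of $R=M^{O(1)}$ colors, where $R$ is a power of
two, such that
\begin{enumerate}[(i)]
\item each entry can be computed in $O^*(t\ell)$ time;
\item each entry is the color of a tile that can be reached from $x$ by
 going from tile to tile along sampled edges; and
\item only $O^*(n/\sqrt t)$ light half-edges belong to tiles that are not
 flat.
\end{enumerate}
\end{lemma}

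\begin{proof}
Let $d\in[3p\ell,6p\ell)$ and $\tau\in[t,2t)$ be powers of two. A sampled
edge is \emph{usable} if each of its half-edges is among the first $d$
sampled half-edges of its tile. By Lemma~\ref{lem:sample}, only
$O^*(pn/t)$ sampled half-edges of open tiles are not usable. We define a
random walk on the tiles. At $x$, we choose $i\in\{1,\dots,2d\}$. If $x$
has an $i$-th sampled half-edge and it is usable, we go to its target.
Otherwise, we stay. A step takes $O^*(\ell)$ time. The transition matrix
$P$ is symmetric, and its diagonal entries are at least $1/2$. Hence, its
eigenvalues lie in $[0,1]$.

Let $\mu_x$ be the distribution of the color after $\tau$ steps from $x$.
In the following sums, $x$ and $y$ range over the open tiles, which the
walk never leaves. Let $\mathbf 1_c$ be the indicator vector of the open
tiles of color $c$. Since $z^{2\tau}(1-z)\le1/(2\tau)$ for $z\in[0,1]$,
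\begin{equation}\label{eq:energy}
 \sum_{x,y}P(x,y)\|\mu_x-\mu_y\|^2
 =2\sum_c\big\langle P^\tau\mathbf 1_c,(I-P)P^\tau\mathbf 1_c\big\rangle
 \le\frac1\tau\sum_c\|\mathbf 1_c\|^2=O^*(M/t).
\end{equation}
Since $P$ is doubly stochastic and a color has at most $t$ tiles, we have
$\sum_y\mu_y(c)\le t$ for all $c$. Thus, for every $x$,
\begin{equation}\label{eq:column}
 \sum_y\langle\mu_x,\mu_y\rangle\le t.
\end{equation}

We give each light bundle $C$ a weight, namely the minimum of $p|C|$ and
the number of its usable half-edges. We spread this weight evenly over
these half-edges. Let $\omega(x,y)$ be the total weight from $x$ to $y$.
Then $\omega(x,y)\le2dP(x,y)$ and $\omega(x,y)\le p\ell/t^2$. We have
$\|\mu_x\|^2\le\|\mu_x-\mu_y\|^2+2\langle\mu_x,\mu_y\rangle$, so
\eqref{eq:energy} and~\eqref{eq:column} yield
\[
 \sum_{x,y}\omega(x,y)\|\mu_x\|^2
 \le 2d\cdot O^*(M/t)+\frac{2p\ell}{t^2}\cdot O^*(Mt)=O^*(pn/t).
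\]
Hence, the light bundles of the tiles with $\|\mu_x\|^2\ge1/\sqrt t$ have
total weight $O^*(pn/\sqrt t)$. By Lemma~\ref{lem:sample}, the weights of
all light bundles fall short of the values $p|C|$ by $O^*(pn/t)$ in
total. So these tiles have $O^*(n/\sqrt t)$ light half-edges.

It remains to fix the walks, which we do as in~\cite{Nisan}. For
$z\in\mathbb F_R$, let $W_0(x,z)$ be the result of the step from $x$ that
is given by the first $\log_2(2d)$ bits of $z$. Let
\[
 W_{i+1}(x,z)=W_i\big(W_i(x,z),h_i(z)\big),
\]
where $h_i$ is an affine map on $\mathbb F_R$. Tiles outside $\mathcal X$
never move. For $x,y\in\mathcal X$, let $P_i(x,y)=\Pr_z[W_i(x,z)=y]$. For
a random $h_i$, each entry of $P_{i+1}-P_i^2$ has mean $0$ and variance
at most $1/R$, by pairwise independence. So for some $h_i$, all entries
have absolute value at most $|\mathcal X|/\sqrt R$. We find such a map by
exhaustive search, in $M^{O(1)}\ell$ time. Let $e_i$ be the largest
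$1$-norm of a row of $P_i-P^{2^i}$. Then $e_0=0$ and
$e_{i+1}\le2e_i+|\mathcal X|^2/\sqrt R$. Hence,
$e_{\log_2\tau}\le1/t$ for a suitable $R=M^{O(1)}$.

The list of $x$ consists of the colors of the tiles
$W_{\log_2\tau}(x,z)$. This gives (i) and~(ii). If $x$ is not flat, then
$\|\mu_x\|\ge2t^{-1/4}-1/t\ge t^{-1/4}$, and (iii) follows.
\end{proof}

The list of a flat tile has several colors from one component of $G$.
Hence, all these colors are open, and the tile is open and lies in
$\mathcal X$.

\subsection{Finding Common Colors}

If two lists have a color in common, their tiles are connected. The next
lemma shows how to make such a coincidence $\Omega(L^2)$ times more
likely at only $O(L)$ times the cost. We set $L=2^{13}$.

An \emph{instance} is a map $a$ from an index set $I$ to a set of
\emph{values}, together with a set of \emph{golden} pairs $(z,z')\in I^2$,
all of which satisfy $a(z)=a(z')$. For independent uniform $z,z'\in I$,
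let
\[
 \col(a)=\Pr[a(z)=a(z')],\qquad \gold(a)=\Pr[(z,z')\text{ is golden}].
\]
Let $h$ be a map from the values to $I\times\{1,\dots,L\}$. The
\emph{chain} of $z\in I$ starts with the index $z$ and its value
$v=a(z)$. If the second component of $h(v)$ is $1$, the chain
\emph{stops}. Otherwise, it continues with the first component of $h(v)$
as its next index. We cut off the chain after $2L$ indices.

This defines a new instance $a^h$ on $I$. If the chain of $z$ stops, then
$a^h(z)$ is its last value. Otherwise, $a^h(z)$ is a new value that is
used only for $z$. A pair $(z,z')$ is golden for $a^h$ if
$a^h(z)=a^h(z')$, and if the lexicographically first pair of positions at
which the two chains have equal values holds a golden pair of $a$.

\begin{lemma}\label{lem:rho}
Let $\col(a)\le\xi\le L^{-10}$, and let $h$ be $8L$-wise independent and
uniform. Let $Y=\gold(a^h)$ if $\col(a^h)\le40L^2\xi$, and let $Y=0$
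otherwise. Then $\E[Y]\ge L^2\gold(a)/40$.
\end{lemma}

\begin{proof}
Let $\nu$ be the distribution of $a(z)$. Every value $v$ has
$\nu(v)\le\sqrt\xi$. We call $v$ \emph{rare} if $\nu(v)\le L^2\xi$. By
Markov's inequality, the value of a uniform index is rare with
probability at least $1-L^{-2}$.

Let $z,z'$ be independent and uniform, and let $\mathcal E$ be the
following event. For some positions $i,i'\le L$, the indices of the
chains of $z$ and $z'$ at these positions form a golden pair, with a
common value $v^*$. The common part of the chains from $v^*$ on stops
within $L$ values. All values on the two initial parts and on the common
part are distinct, and all of them except possibly $v^*$ are rare. On
$\mathcal E$, the pair $(z,z')$ is golden for $a^h$. Hence,
\begin{equation}\label{eq:Y}
 \E[Y]\ge\E\Big[\mathbf 1_{\mathcal E}\cdot
 \Big(1-\frac{\col(a^h)}{40L^2\xi}\Big)\Big].
\end{equation}
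The right side is an average of terms that each depend on at most four
chains, and thus on at most $8L$ values of $h$. To evaluate it, we may
assume that $h$ is fully independent.

Fix $i$, $i'$ and the golden pair, and reveal the chains step by step.
The two prescribed indices appear with probability $|I|^{-2}$. There are
at most $3L$ other indices. Their values are all rare, distinct, and
different from $v^*$ with probability at least
$1-3L(L^{-2}+3L\sqrt\xi)\ge1-4/L$. The initial parts do not stop with
probability at least $(1-1/L)^{2L-2}\ge e^{-2}$, and the common part
stops in time with probability at least $1-1/e$. The product is at least
$|I|^{-2}/20$. The events for different choices are disjoint, so
$\Pr[\mathcal E]\ge L^2\gold(a)/20$.

Now condition on an outcome of the two chains in $\mathcal E$, and let
$V$ be the set of their values. Then
$\nu(V)\le\sqrt\xi+3L^3\xi\le2\sqrt\xi$. Consider two more chains with
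independent uniform starts. A chain that enters $V$ stays in $V$, and a
chain that repeats a value sees no new values afterwards. Until a chain
enters $V$, repeats a value, or meets the other chain, its indices are
fresh. We can therefore draw these indices from two independent sequences
of $2L$ uniform indices. The chains have a common value only if the
sequences have a common value or both have a value in $V$. This has
probability at most $4L^2\xi+(2L\nu(V))^2\le20L^2\xi$. Thus,
$\E[\col(a^h)\mid\mathcal E]\le20L^2\xi$, and the lemma follows
from~\eqref{eq:Y}.
\end{proof}

By iterating Lemma~\ref{lem:rho}, we obtain a few tests that connect
almost all flat tiles to fixed \emph{hubs}.

\begin{lemma}\label{lem:tests}
In $O^*(n^{3/2})$ time, we can compute $O(\log^2n)$ bits that define
$J=M^{O(1)}$ tests on tiles, such that
\begin{enumerate}[(i)]
\item each test can be run in $O^*(qn/J)$ time;
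\item if $A$ is a union of colors that no sampled edge leaves, then the
 tiles that pass a given test are all inside $A$ or all outside $A$; and
\item only $O^*(qn)$ half-edges belong to flat tiles that pass no test.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\xi_i=(40L^2)^i\xi_0$, and let $K$ be maximal with
$\xi_K\le L^{-10}$. We set
\[
 J=\big\lceil16Nq^{-2}(80/L^2)^K\big\rceil,\qquad
 \sigma_i=\frac{Jq}{16N}\Big(\frac{L^2}{80}\Big)^i,
\]
so that $\sigma_K\ge1/q$. Let $I$ be a set of $2R$ indices.

Test $j$ consists of a slot, hash functions $h_{j,1},\dots,h_{j,K}$, and
a pair in $I^2$. If the slot is empty, no tile passes. Otherwise, the
tile to which the half-edge in the slot belongs is the hub $x_j$. For a
tile $y$, let the instance $a_{y,j,0}$ be the list of $y$ followed by the
list of $x_j$. A pair is golden if its first index is in the first list,
its second index is in the second list, and the colors agree. For
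$1\le i\le K$, let $a_{y,j,i}$ be obtained from $a_{y,j,i-1}$ by applying
$h_{j,i}$. The tile $y$ \emph{passes} if the pair of the test is golden
for $a_{y,j,K}$. In this case, the lists of $y$ and $x_j$ have a common
color. So (ii) follows from Lemma~\ref{lem:lists}(ii).

To decide whether a pair is golden, we compute two chains and make one
recursive call. A test thus reads $O((2L)^K)$ entries of the lists. Since
$40L^2<2^{32}$, we have $2^{-K}=O(t^{-1/64})$. Since $160/L<2^{-5}$, it
follows that $(160/L)^K=O(t^{-5/64})=O(q^3)$. Moreover,
$(2L)^K\le\sqrt t$ and $Nt\ell=O^*(n)$. Hence,
\[
 J\cdot(2L)^K\cdot t\ell
 =O^*\big(nq^{-2}(160/L)^K+t^{3/2}\ell\big)=O^*(qn),
\]
which proves~(i).

We now choose the tests. As values, we use the names of the colors modulo
a prime of size $M^{O(1)}$ that keeps the colors of the tiles in
$\mathcal X$ distinct. Such a prime exists, since each difference of two
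names has at most $\log_2n$ prime factors. Then all values, including the
new ones, have $O(\log M)$ bits. We choose the slots of all tests first,
then the functions $h_{j,1}$ of all tests, and so on, and the pairs last.
In each of these $K+2$ steps, we use a family in which the choices for
different $j$ are uniform and pairwise independent. For the hash
functions, we take polynomials of degree less than $8L$ over a binary
field of size $M^{O(1)}$ whose coefficients are affine functions of $j$.
Each family has $M^{O(1)}$ members.

Let the \emph{mass} $\theta(x)$ of a tile be the fraction of the slots
that hold a half-edge of $x$. The \emph{score} of $(y,j,i)$ is
$\gold(a_{y,j,i})$ if the hub $x_j$ exists and is flat and
$\col(a_{y,j,i})\le\xi_i$. Otherwise, it is $0$. The score lies in
$[0,\xi_i]$. Let $S_i(y)$ be the sum of the scores over all $j$. A flat
tile $y$ \emph{survives} step $i$ if $S_{i'}(y)\ge\sigma_{i'}$ for all
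$i'\le i$, where step $0$ is the choice of the slots. In each step, we
take the member of the family that maximizes the surviving mass. In the
last step, we maximize the mass of the flat tiles that pass a test. All
this takes $M^{O(1)}\ell$ time by exhaustive search.

Let $\bar\nu=\sum_{x\text{ flat}}\theta(x)\nu_x$. This vector is
supported on at most $N$ colors. So the colors $c$ with $\bar\nu(c)<q/N$
contribute at most $q$ to its sum. Hence, except for a mass of $2q$, each
flat tile $y$ has at least half of its list on the other colors, and then
$\langle\nu_y,\bar\nu\rangle\ge q/(2N)$. If $y$ and $x_j$ are flat, then
$\col(a_{y,j,0})\le\xi_0$ and
$\gold(a_{y,j,0})=\langle\nu_y,\nu_{x_j}\rangle/4$. Thus, for random
slots, each such tile $y$ has $\E[S_0(y)]\ge Jq/(8N)=2\sigma_0$.

If $y$ survives step $i-1$, then Lemma~\ref{lem:rho} gives
$\E[S_i(y)]\ge2\sigma_i$ for a random choice in step $i$. In both cases,
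$S_i(y)$ is a sum of pairwise independent terms in $[0,\xi_i]$. By
Chebyshev's inequality, it is less than $\sigma_i$ with probability at
most $2\xi_i/\sigma_i$. These bounds grow geometrically with $i$, so we
lose a total mass of $2q+O(\xi_K/\sigma_K)=O(q)$. Finally, if $y$
survives step $K$, then for random pairs, it passes at least
$\sigma_K\ge1/q$ tests in expectation. By Chebyshev's inequality, it
passes none with probability at most $q$.

Hence, the flat tiles that pass no test have mass $O(q)$, that is, they
have $O(qpn)$ sampled half-edges. Now (iii) follows from
Lemma~\ref{lem:sample}.
\end{proof}

\subsection{The Certificate}

For each tile, we keep only one half-edge per heavy bundle and one per
test, in addition to a small set of exceptions.

\begin{lemma}\label{lem:cert}
After $O^*(n^2/t)$ time for preprocessing, we have an
$(s_1,s_2)$-certificate $F$ with $|F|=O^*(qn)$ and $T_F=O^*(qn^2)$.
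\end{lemma}

\begin{proof}
We apply Lemmas~\ref{lem:sample}, \ref{lem:lists} and~\ref{lem:tests}.
For an open tile $x$, let $F(x)$ consist of the following half-edges of
$x$:
\begin{enumerate}[(a)]
\item all sampled half-edges;
\item the first half-edge of each heavy bundle;
\item for each test, the first half-edge whose target passes it, if there
 is one; and
\item all light half-edges whose target passes no test.
\end{enumerate}

Let $A$ be an open union of colors. If a sampled half-edge leaves $A$, it
is listed in~(a). Suppose that none does, and let $e$ be a half-edge from
a tile $x$ inside $A$ to a tile $y$ outside $A$. If $e$ is heavy, then
(b) contains a half-edge from $x$ to $y$. If $y$ passes a test, then (c)
contains a half-edge of $x$ whose target passes the same test. This
target is outside $A$, by Lemma~\ref{lem:tests}(ii). In the remaining
case, $e$ is listed in~(d). Hence, $F$ is a certificate.

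There are $M^{O(1)}\le\sqrt n$ half-edges of types (a), (b) and~(c). The
opposite of a half-edge of type~(d) is light and belongs to a tile that
passes no test. By Lemmas~\ref{lem:lists}(iii) and~\ref{lem:tests}(iii),
there are $O^*(qn)$ such half-edges.

To generate~(c), we scan $x$ once for each test. To generate (b) and~(d),
we go through the bundles of $x$. Altogether, we run each test at most
twice for each half-edge. By Lemma~\ref{lem:tests}(i), we get
$T_F=O^*(n\cdot qn+t^2n\ell)=O^*(qn^2)$.
\end{proof}

We can now combine the two parts of the algorithm and prove our main
result.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ such that the following holds. Let
$G$ be an undirected graph with $n$ vertices and $m$ edges, stored in
read-only adjacency arrays that are sorted or have cross pointers. We can
report the vertex sets of all connected components of $G$, and decide
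whether two given vertices are connected, deterministically in
$O\big((n+m)^{2-c}\big)$ time using $O(\log^3n)$ bits of workspace.
\end{theorem}

\begin{proof}
After the degree reduction, we may again assume that $G$ has $n$ vertices
and maximum degree three. By Theorem~\ref{thm:simple}, we build the
hierarchy up to stage $s_2$ in $O^*(nt\ell)=O^*(n^2/t)$ time. We then
compute the certificate of Lemma~\ref{lem:cert}. With this certificate,
we apply Lemma~\ref{lem:stage} until $\ell_s^{1-\varepsilon}>n$. There
are $O(\log n)$ stages, and we always have $u_s=O^*(n)$. So they take
\[
 O^*\big(n\ell+qn^2+(M+qn)\,n\big)=O^*(qn^2)
\]
time. By (R2), the final blocks are the components of $G$.

By Observation~\ref{obs:nav}, we can now find the component of a vertex
in $O^*(n)$ time. To report all components, we enumerate the tiles in
$O^*(n\ell)$ time. A tile that is not open is a component, and we list
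it. For each of the $O^*(M)$ open tiles, we find its final block, and we
list this block if it has the same name as the tile.

The total time is $O^*(qn^2)=O(n^{2-c})$ for $c=\gamma/80$. The hierarchy
needs $O(\log^3n)$ bits, as in Theorem~\ref{thm:simple}. The certificate
is described by $O(\log^2n)$ bits. The lists and the tests are evaluated
by recursions of depth $O(\log n)$ with $O(1)$ words per call, and only a
constant number of enumerations are active at any time.
\end{proof}

\section{Conclusion}

Our algorithm also counts the components. A graph is bipartite if and
only if its bipartite double cover has twice as many components as the
graph itself, so bipartiteness can be tested within the same bounds.

It would be interesting to obtain a reasonable value of $c$. The main
loss comes from the exhaustive searches in Section~\ref{sec:improve},
which force the number of open tiles to be a very small power of $n$. We
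also leave open whether deterministic subquadratic time is possible with
$O(\log n)$ bits of workspace.

\end{document}
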